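# Local model diagrams for all parahoric levels and all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Pappas and Rapoport that canonical integral models of Shimura varieties with parahoric level have scheme-theoretic local model diagrams. In particular, the 2-adic canonical models of all Shimura varieties of abelian type are étale locally isomorphic to their local models. We also identify the formal completions of all parahoric integral local Shimura varieties with those of their local models, with no restriction on the prime or the group.

## 1. Introduction

Fix a prime $p$, and put $k=\overline{\mathbb F}_p$ and $W=W(k)$. Let $G/\mathbb Q_p$ be a connected reductive group, $\mathcal G$ a parahoric model, and $\mu$ a minuscule conjugacy class of cocharacters. Let $E$ be a finite extension of the reflex field, and let $O=O_{\breve E}$, with uniformizer $\pi$. Write $M$ for the local model of $(\mathcal G,\mu)$, over $O_E$ or $O$.

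Let $\mathscr S$ be a normal, flat, separated $O_E$-scheme of finite type, with a $\mathcal G$-shtuka $\mathscr P$ bounded by $\mu$ on the v-sheaf $\mathscr S^{\diamond/}$ of [PR1]. Restricting $\varphi^*\mathscr P$ to the leg gives a torsor $P^v$ with an equivariant map $q^v:P^v\to M^\diamond$ [PR1, §4.9]. A *scheme-theoretic local model diagram* is a diagram of schemes
$$\mathscr S\longleftarrow P\xrightarrow{\ q\ }M$$
inducing $(P^v,q^v)$, in which $P$ is a $\mathcal G$-torsor and $q$ is equivariant and smooth. Pappas and Rapoport conjecture that it exists for canonical integral models of Shimura varieties [PR1, Conjecture 4.9.2].

### Previous results

- For $p>2$ and abelian type, Kisin–Pappas [KP] and Kisin–Pappas–Zhou [KPZ] constructed local model diagrams, in general for the adjoint group. These were compared with the v-sheaf diagram in [DHKZ] and [MW].
- For $p=2$, Kim–Madapusi Pera [KM] treated hyperspecial level, and Yang [Ya] treated some further cases. Mao–Wu [MW, Theorem D], extending [PR1, DHKZ, DY], constructed canonical models for all abelian type data at all primes. They point out that their construction gives no new local model diagrams.
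- The local statement, Theorem 3 below, was known for abelian type with $p>2$, and for certain groups of types A and C with $p=2$ [PR2]. Ito [It], after Bartling [Ba], proved it for reductive $\mathcal G$. For parahorics contained in a hyperspecial subgroup, Takaya [Ta] proved representability of the formal completions, without identifying them with those of $M$.

### New results

Let $b\in G(W[1/p])$ be such that $y=b^{-1}\mathcal G(W)$ lies in $M(k)$. Write $\widehat{\mathcal M}_b$ for the formal completion of the integral local Shimura variety $\mathcal M^{\rm int}_{\mathcal G,b,\mu}$ at its base point, over $O$. The completion at any $k$-point has this form, after $\varphi$-conjugating $b$.

**Theorem 1.** *Suppose that:*

*(a) over $\mathscr S_E$, the pair $(P^v,q^v)$ comes from an algebraic $G$-torsor $P_E$ and a morphism $q_E:P_E\to M_E$;*

*(b) the formal completion of $\mathscr S_O$ at each $k$-point is isomorphic, as a v-sheaf with a shtuka, to some $\widehat{\mathcal M}_b$.*

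*Then $\mathscr S$ has a scheme-theoretic local model diagram.*

For a Shimura variety one takes the usual quotient $\mathcal G^c$ as the group. Then (a) holds by [DLLZ], with $P_E$ the standard principal bundle, and (b) is one of the axioms for a canonical model. Thus we obtain the following.

**Corollary 2.** *Conjecture 4.9.2 of [PR1] holds for every canonical integral model with parahoric level. In particular, for every Shimura datum of abelian type, every prime including $2$, and every parahoric level, the canonical model is étale locally isomorphic to the local model and has reduced special fibre.*

The main step is local.

**Theorem 3.** *For every $(\mathcal G,\mu,b)$ as above, $P^v$ has a section $s$ over $\widehat{\mathcal M}_b$ such that $q^v\circ s$ induces an isomorphism*
$$\widehat{\mathcal M}_b\xrightarrow{\ \sim\ }\operatorname{Spd}\widehat{\mathcal O}_{M,y}.$$

This also settles the conjecture of Gleason and Pappas–Rapoport on formal completions [PR1, Conjecture 3.3.5] for all parahorics. We do not prove global representability of $\mathcal M^{\rm int}_{\mathcal G,b,\mu}$, or the existence of canonical models beyond abelian type.

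### Method

We use the key idea of Ito [It]. One builds a family over Breuil–Kisin rings and transports it to perfectoid rings. One then proves its universality using the fact that Frobenius improves a congruence modulo $[\varpi]$ to one modulo $[\varpi]^p$.

Two obstacles arise at parahoric level. First, $M$ is singular, so it has no Breuil–Kisin ring. We use such rings only at two discrete valuations, and then descend by an averaging argument based on the $F$-rationality of Schubert varieties (§§4–5).

Second, the obvious family is not known to be versal. This is the difficulty, noticed by Hoff, that led to the "very good" embeddings of [KPZ]. We avoid it by first representing the total space of the torsor and then choosing a transversal slice (§6).

## 2. Notation and results used

A *test ring* is an untilted product of points over $O$. This is a ring $B=\prod_j C_j^+$, where the $C_j^+$ are open bounded valuation rings in complete algebraically closed nonarchimedean fields, topologized by a pseudo-uniformizer. Test rings give a basis of the v-topology.

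Put $A=W(B^\flat)$, with Frobenius $\varphi$ and $\ker(\theta:A\to B)=(\xi)$. The letter $\varpi$ denotes a pseudo-uniformizer of $B^\flat$ or its image in $B$. We will use that
$$A=A[1/\xi]\cap B_{\rm dR}^+,\qquad \xi\text{ is a nonzerodivisor in }A/[\varpi].\tag{2.1}$$
If $\varpi\mid p$, then $(\xi)=(p)$ in $A/[\varpi]$.

Let $\rho:A\to W(B)$ be the map with ghost components $\theta\varphi^n$. It sends $[\varpi]$ to $[\varpi]$, and
$$[\varpi]W(B)=\{(x_i):x_i\in\varpi^{p^i}B\}.$$
The kernel of $A\to W_n(B)$ is generated by $\xi_n=\xi\varphi^{-1}(\xi)\cdots\varphi^{1-n}(\xi)$ [BMS, Lemma 3.12]. Moreover,
$$[\varpi]W(B)\subset\rho([\varpi^{1/p}]A).\tag{2.2}$$
This can be checked on each factor. In characteristic $p$, $\rho$ is the identity. In characteristic $0$, the cokernel of $\rho$ for $O_C$ is killed by $W(\mathfrak m_{C^\flat})$ [BMS, Lemma 3.23], and $W(\mathfrak m_{C^\flat})\subset W(C^{\flat+})$.

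Fix coordinates on the formal group $\widehat{\mathcal G}\cong\operatorname{Spf}\mathbb Z_p[[T_1,\dots,T_r]]$. Define
$$\mathcal K(B)=\bigcup_\varpi\widehat{\mathcal G}([\varpi]A),\qquad \mathcal W(B)=\bigcup_\varpi\widehat{\mathcal G}([\varpi]W(B)),\qquad \mathcal K_1=\ker(\theta|_{\mathcal K}).$$
Then $\mathcal K/\mathcal K_1=\widehat{\mathcal G}^\diamond$, and $\rho:\mathcal K(B)\to\mathcal W(B)$ is onto by (2.2). Using the coordinates, an element $\gamma\in\mathcal W(B)$ has Witt components $\gamma_i\in B^r$.

For $m\in\mathcal G(A[1/\xi])$, let $z(m)=m^{-1}L^+\mathcal G\in\mathrm{Gr}_{\mathcal G}$. Put
$$X(B)=\{m:\ z(m)\in M^\diamond,\ \ m\equiv b\bmod[\varpi]\text{ for some }\varpi\mid p\}.$$

We use the following known results.

**(I1)** [AGLR, Theorem 1.2], [GL]. The scheme $M$ is projective, flat and normal, with reduced special fibre. Its generic fibre is the flag variety of $\mu$. The action of $L^+\mathcal G$ on $M^\diamond\subset\mathrm{Gr}_{\mathcal G}$ factors through an action of $\mathcal G$ on $M$. The construction is functorial.

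**(I2)** Let $F/\mathbb Q_p$ be finite, and let $H/O_F$ be split reductive with simply connected derived group. For $\operatorname{Res}_{O_F/\mathbb Z_p}H$, the special fibre of $M$ is equivariantly isomorphic to a product of Schubert varieties in the affine Grassmannian of $H_k$ ([Le], [FHLR, Theorem 1.2], and the comparison following [AGLR, Theorem 1.2]). These varieties are normal and Gorenstein [Zh, Theorem 2.1.21], and $F$-rational [FHLR, §4].

**(I3)** The functor $\diamond$ is fully faithful on normal flat formal schemes locally formally of finite type over $O_E$ or $O$ [SW, Proposition 18.4.1]. On the generic fibre of such a formal scheme, every analytic function bounded by $1$ is a formal function [dJ, Theorem 7.4.1].

**(I4)** [Gl, §2], see also [PR1, §3.4]. The map $z$ identifies the sheaf quotient of $X$ by left translation under $\mathcal K$ with $\operatorname{Spd}\widehat{\mathcal O}_{M,y}$. The right action
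$$m\cdot g=\varphi^{-1}(g)^{-1}\,m\,g\qquad(g\in\mathcal K)$$
is free, with sheaf quotient $\widehat{\mathcal M}_b$. Here $m$ corresponds to the trivial torsor with Frobenius $m$.

**(I5)** A morphism of parahoric data that induces an isomorphism on adjoint groups, with corresponding parahorics, induces isomorphisms on $M$ and on $\widehat{\mathcal M}_b$ over $O$ ([SW, §21.5], [PR2, Proposition 5.3.1]).

**(I6)** [Gü]. For a perfectoid ring $B_0$ with its $p$-adic topology, finite projective $W(B_0^\flat)$-modules are equivalent to families of vector bundles on $\mathcal Y_{[0,\infty)}$ over $\operatorname{Spd}(B_0,B_0)$.

**Lemma 2.1.** *Let $m\in X(B)$ and $f\in A$. If $g\in\mathcal G(A)$ and $g\equiv1\bmod\xi f$, then $mgm^{-1}\in\mathcal G(A)$ and $mgm^{-1}\equiv1\bmod f$.*

*Proof.* By (I1), $g$ fixes $z(m)$. So $mgm^{-1}$ is integral by (2.1).

Let $\operatorname{Spec}D$ be the dilatation of $\mathcal G_A$ along the identity modulo $\xi$. It is smooth over $A$, and $D/\xi$ is a polynomial ring over $B$. Every $B$-point lifts to an $A$-point, and a nonzero polynomial cannot vanish on $B^r$. Hence an element of $D[1/\xi]$ that is integral on all $A$-points belongs to $D$.

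Conjugation by $m$ therefore extends to a morphism $\operatorname{Spec}D\to\mathcal G_A$. The point of $\operatorname{Spec}D$ defined by $g$ is the identity modulo $f$, so its image is too. ∎

For $g\in\mathcal K_1(B)$ put $\Phi_m(g)=\varphi(mgm^{-1})$. Lemma 2.1 and (2.1) give
$$g\equiv1\bmod[\varpi]\ \Longrightarrow\ \Phi_m(g)\equiv1\bmod[\varpi^p],\tag{2.3}$$
$$g\equiv1\bmod\xi_{n+1}\ \Longrightarrow\ \Phi_m(g)\equiv1\bmod\xi_n.\tag{2.4}$$

## 3. Group-theoretic reductions

Let $G^*$ be the quasi-split inner form of $G$, and let $T$ be a maximal torus of a Borel subgroup of $G^*$.

**Lemma 3.1.** *It suffices to prove Theorem 3 when $G_{\rm der}$ is simply connected and $T$ is an induced torus.*

*Proof.* Let $F$ split $T$, and represent $\mu$ by a dominant cocharacter of $T_E$. The norm and the norm of $\mu$ define a map
$$T'=\operatorname{Res}_{F/\mathbb Q_p}T_F\times\operatorname{Res}_{E/\mathbb Q_p}\mathbb G_m\longrightarrow T.$$
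The homomorphism $G^*_{\rm sc}\rtimes T'\to G^*$ is an isomorphism on adjoint groups. Its source has simply connected derived group and induced maximal torus $T_{\rm sc}\times T'$, and $\mu$ lifts to it over $E$. Inner twisting gives $\widetilde G\to G$. Let $\widetilde{\mathcal G}$ be the corresponding parahoric.

The map $\widetilde{\mathcal G}(W)\to\mathcal G(W)$ is onto. Indeed, it is onto on root groups, and the Iwahori subgroup of $T(W[1/p])$ consists of norms of bounded elements from a splitting field [KaP, §2.5]. Since the local models agree, $b$ lifts to an element defining a point of the local model of $\widetilde{\mathcal G}$. By (I5), a section as in Theorem 3 for $\widetilde{\mathcal G}$ pushes out to one for $\mathcal G$. ∎

We make these two assumptions until the end of §6. Embeddings of the following kind are used in [AGLR, KPZ]. We include a proof that covers the wild unitary groups.

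**Lemma 3.2.** *There are a finite extension $F/\mathbb Q_p$ and a split reductive model $H$ of $G_F$ such that $G\to\operatorname{Res}_{F/\mathbb Q_p}G_F$ extends to a homomorphism*
$$\mathcal G\to\mathcal G'=\operatorname{Res}_{O_F/\mathbb Z_p}H$$
*which is injective on Lie algebras modulo $p$.*

*Proof.* Since $\mathcal G$ is closed in the restriction of scalars of any unramified base change, we may work over a finite unramified extension. We choose it so that $G$ becomes quasi-split with totally ramified splitting field. We may assume that $\mathcal G$ belongs to a rational point $x$ in the apartment of $T$.

Use a Chevalley–Steinberg system as origin, and write $\omega$ for the valuation. For a nondivisible relative root $a$, put $r_a=-a(x)$. The root groups of $\mathcal G$ are as follows [BT, §§4.1–4.3].

- If $a$ is not multipliable, the root group is $\{u\in L_a:\omega(u)\ge r_a\}$, where $L_a$ is the root field.
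- If $a$ is multipliable, it consists of the pairs $(u,w)\in L_a^2$ with $w+\bar w=u\bar u$ and $\omega(w)\ge2r_a$. The coordinates on the absolute roots $\alpha,\bar\alpha,\alpha+\bar\alpha$ are $u,\bar u,-w$.

In the second case, let $\lambda$ have maximal valuation subject to $\lambda+\bar\lambda=1$, and put $\epsilon=-\omega(\lambda)/2\ge0$. Every pair in the root group has $\omega(u)\ge r_a+\epsilon$. The weight spaces of $a$ and $2a$ in $\operatorname{Lie}\mathcal G$ are
$$\{u:\omega(u)\ge r_a+\epsilon\},\qquad\{w:w+\bar w=0,\ \omega(w)\ge2r_a\}.$$

Multipliable roots come from absolute factors of type $A_{2n}$. Index their roots as $e_i-e_j$ with $|i|,|j|\le n$, so that $\{\alpha,\bar\alpha\}=\{e_i-e_0,\ e_0-e_{-i}\}$. Choose $\nu\in X_*(T)_{\mathbb Q}$ such that $(e_0-e_i)(\nu)=\epsilon$ for all $i\ne0$ on each such factor, and such that $\nu$ vanishes on the roots of all other factors.

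Choose a totally ramified splitting field over which $x+\nu$ is hyperspecial, and let $H$ be the corresponding model. Its root groups for $\alpha,\bar\alpha,\alpha+\bar\alpha$ have levels $r_a+\epsilon,\ r_a-\epsilon,\ 2r_a$. Above a non-multipliable, nondivisible root $a$ they have level $r_a$.

Thus the root groups and the torus of $\mathcal G(W)$ map into $H(O_{\breve F})$. They generate $\mathcal G(W)$, so the homomorphism extends [BT, 1.7.6]. The displayed levels show that each nonzero weight space of $\operatorname{Lie}\mathcal G$ is saturated in $\operatorname{Lie}H$. The same holds in weight zero, because $T$ is induced. ∎

The image of $\mu$ is minuscule. Primes will denote the objects attached to $\mathcal G'$.

## 4. An averaging lemma

In §§4–5, put $R=\widehat{\mathcal O}_{M',y'}$, with maximal ideal $\mathfrak m$.

Every point of a Schubert variety in the affine Grassmannian is conjugate to a torus-fixed point. The translated big cell at that point is contracted to it by a conjugate of loop rotation. By (I2), $R/\pi$ is therefore the completion of a finitely generated graded domain $Q=\bigoplus_{i\ge0}Q_i$, with $Q_0=k$, which is Gorenstein and $F$-rational.

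Lift homogeneous generators of $Q$ to get a surjection $O[[x_1,\dots,x_l]]\to R$. Give each $x_i$ its degree as weight. Give $\pi$ a weight $e$ larger than the degrees of the generators and of a set of defining relations of $Q$. Let $\mathrm{Fil}^jR$ be the resulting filtration. Then
$$\mathfrak m^j\subset\mathrm{Fil}^jR\subset\mathfrak m^{\lceil j/e\rceil}.$$

By the choice of $e$, there is a surjection $Q[\bar\pi]\to\operatorname{gr}R$. Both rings have dimension $\dim R$ and the source is a domain, so this is an isomorphism. The order function of the filtration is therefore a valuation $v$. We are free to multiply all weights by a positive integer. We also use the $\pi$-adic valuation $v_\pi$.

Let $R^+$ be the absolute integral closure of $R$, and let $B_0$ be its $p$-adic completion. This is a $p$-torsion-free local perfectoid ring with residue field $k$.

For $w\in\{v,v_\pi\}$ we use the following notation:

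- $K_w$ is the completion of $\operatorname{Frac}R$, and $O_w$ is its ring of integers;
- $\overline O_w$ is the ring of integers in a completed algebraic closure of $K_w$;
- $\Sigma_w$ is the set of $R$-algebra maps $R^+\to\overline O_w$.

For $f$ in $\operatorname{Frac}R^+$ or in $B_0[1/p]$, put $w(f)=\inf_{\tau\in\Sigma_w}w(\tau f)$. For a matrix, take the minimum over its entries. Normality gives two facts:

**(4.1)** If $f\in R^+$ and $v(f)\ge j$, its minimal polynomial $Z^d+\sum c_iZ^{d-i}$ has $c_i\in\mathrm{Fil}^{ij}R$.

**(4.2)** If $f\in B_0[1/p]$ and $v_\pi(f)\ge0$, then $f\in B_0$.

For (4.2), approximate $f$ by an element of $R^+[1/p]$.

**Lemma 4.1.** *Let $S\subset R^+$ be a normal domain finite over $R$. There is an $R$-linear map $\psi:S\to R$ with $\psi(1)=1$ whose extension to fraction fields satisfies*
$$w(f)\ge j\ \Longrightarrow\ w(\psi f)\ge j\qquad(j\in\mathbb Z,\ w\in\{v,v_\pi\}).$$

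*Proof.* We apply the deformation argument of Ma–Schwede [MS] to the Rees algebras
$$\mathbf R=\bigoplus_{j\in\mathbb Z}(\mathrm{Fil}^jR)\,t^{-j}\ \subset\ \mathbf S=\bigoplus_{j\in\mathbb Z}\{f\in S:v(f)\ge j\}\,t^{-j}.$$
The ring $\mathbf R$ is of finite type over $R$. By (4.1) and excellence, $\mathbf S$ is finite over it.

Let $\widehat{\mathbf R}$ be the completion at the homogeneous maximal ideal, and let $d$ be its dimension. Since $\mathbf R/t=Q[\bar\pi]$, the ring $\widehat{\mathbf R}$ is a Gorenstein domain and $\widehat{\mathbf R}/t$ is $F$-rational.

Choose a domain quotient of $\mathbf S\otimes_{\mathbf R}\widehat{\mathbf R}$ containing $\widehat{\mathbf R}$. By André's theorem [An], it has a balanced big Cohen–Macaulay algebra $\mathfrak B$. Then $\mathfrak B/t$ is a big Cohen–Macaulay algebra over $\widehat{\mathbf R}/t$.

For a complete local domain of characteristic $p$, extending an ideal to such an algebra and contracting it back gives an ideal inside its tight closure [Ho]. Parameter ideals of an $F$-rational ring are tightly closed. So for a system of parameters $\underline t$ of $\widehat{\mathbf R}$ beginning with $t$, the first map in
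$$\widehat{\mathbf R}/(\underline t)\longrightarrow\mathfrak B/(\underline t)\longrightarrow H^d_{(\underline t)}(\mathfrak B)$$
is injective. The second is injective because $\underline t$ is regular on $\mathfrak B$.

The socle of the top local cohomology of $\widehat{\mathbf R}$ thus survives in that of $\mathfrak B$. Hence $H^d(\mathbf R)\to H^d(\mathbf S)$ is injective. By local duality and the Gorenstein property, evaluation at $1$ gives a map $\operatorname{Hom}_{\mathbf R}(\mathbf S,\mathbf R)\to\mathbf R$ that is onto at the homogeneous maximal ideal.

The image of this map is a homogeneous ideal, so there is a retraction $\mathbf S\to\mathbf R$ of degree zero. Setting $t=1$ gives $\psi$, with the required inequality for $v$ on $S$. Clearing denominators from $R$ extends it to $\operatorname{Frac}S$. The inequality for $v_\pi$ follows by localizing at $(\pi)$. ∎

For $n\ge0$, define open subgroups of $\mathrm{GL}_N(\overline O_w)$ by
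$$U_{v_\pi,n}=\{g:g\equiv1\bmod p^n\},\qquad U_{v,n}=\{1+p^nx:v(x)\ge p^n\}.$$

**Lemma 4.2.** *Let $s\in\mathrm{GL}_N(B_0[1/p])$. Suppose that for both $w$ there is $s_w\in\mathrm{GL}_N(K_w)$ with $\tau(s)s_w^{-1}\in U_{w,n}$ for all $\tau\in\Sigma_w$. Then there is $x\in\mathrm{Mat}_N(B_0)$ with $v(x)\ge p^n$ such that $(1+p^nx)s$ has entries in $R[1/p]$.*

*Proof.* We may multiply $s$ on the left by a matrix $p$-adically close to $1$, and we may perturb $s_w$. So assume that $s$ has entries in $S[1/p]$, with $S$ as in Lemma 4.1, and that $s_w$ has entries in $\operatorname{Frac}R$.

Put $d=\psi(s)$, entry by entry. Then
$$ds_w^{-1}-1=\psi(ss_w^{-1}-1),\qquad ds^{-1}=(ds_w^{-1})(ss_w^{-1})^{-1}.$$
By Lemma 4.1, $x=p^{-n}(ds^{-1}-1)$ satisfies $v(x)\ge p^n$ and $v_\pi(x)\ge0$. It is integral by (4.2). ∎

## 5. Rigidification

**Proposition 5.1.** *There is a map $h:X(B)\to\mathcal W(B)$, natural in the test ring $B$, such that*
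$$h(gm)=\rho\varphi(g)\,h(m)\qquad(g\in\mathcal K(B)),\tag{5.1}$$
*and such that $h(b)=1$ when $B$ has characteristic $p$. The same holds for $\mathcal G'$.*

*Proof.* Choose a closed embedding $\mathcal G'\subset\mathrm{GL}_N$. By Lemma 3.2, $\widehat{\mathcal G}\to\widehat{\mathrm{GL}}_N$ is a closed immersion of formal Lie groups. A smooth transversal through the identity gives a pointed retraction $\widehat{\mathrm{GL}}_N\to\widehat{\mathcal G}$, equivariant for left translation. The same is true for $\mathcal G'$. So it suffices to construct $h$ on $X'$ with values in $\bigcup_\varpi\widehat{\mathrm{GL}}_N([\varpi]W(B))$.

**Step 1: a matrix over $B_0$.** Put $A_0=W(B_0^\flat)$. The map $\operatorname{Spd}B_0\to M'^\diamond\to\mathrm{Gr}_{\mathrm{GL}_N}$ is a bounded modification of the trivial bundle. By (I6), and because $A_0$ is local, it comes from a lattice $m_0^{-1}A_0^N$ with $m_0\in\mathrm{GL}_N(A_0[1/\xi])$. We may multiply $m_0$ on the left by $\mathrm{GL}_N(A_0)$. We first arrange that $m_0$ specializes to $b$ under $A_0\to W$.

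Let $\mathfrak a\subset A_0$ be generated by the Teichmüller lifts of the nonunits of $B_0^\flat$. The kernel $J$ of $A_0/\mathfrak a\to W$ satisfies $J=pJ$, so $J\to J[1/p]$ is onto. The image of $bm_0^{-1}$ lies in $1+\mathrm{Mat}_N(J[1/p])$, and therefore lifts to $\mathrm{GL}_N(A_0)$. After another left multiplication we thus have
$$m_0\equiv b\pmod{[a_1],\dots,[a_c]}\tag{5.2}$$
for finitely many nonunits $a_i\in B_0^\flat$, one of which is $p^\flat$. Some power of each $a_i^\sharp$ lies in $\mathfrak mB_0$.

**Step 2: Breuil–Kisin matrices.** Fix $w\in\{v,v_\pi\}$. Choose a Cohen ring $C_w\subset O_w$ and a uniformizer $\pi_w$, and write $O_w=\mathfrak S/(\mathcal E)$ with $\mathfrak S=C_w[[u]]$. Give $\mathfrak S$ the Frobenius that raises $u$ and a lifted $p$-basis to the $p$-th power. Compatible $p$-power roots give a Frobenius-equivariant map
$$\iota:\mathfrak S\to A_w=W(\overline O_w^\flat)$$
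lifting $O_w\to\overline O_w$, with $\iota(u)=[\pi_w^\flat]$ and $(\iota\mathcal E)=(\xi)$.

Let $\mathfrak D$ be the completed local ring of $\mathfrak S$ at $(\mathcal E)$. It is an $\breve E$-algebra by Hensel's lemma, with residue field $K_w$. Represent $\mu$ over $\breve E$. The tautological $K_w$-point of the flag variety is the translate of the point attached to $\mu$ by an element of $G'(K_w)$. Lift that element to $g\in G'(\mathfrak D)$.

The $\mathfrak S$-module
$$\mathfrak S[1/\mathcal E]^N\cap g\,\mu(\mathcal E)\mathfrak D^N$$
is finite and reflexive. It is free because $\mathfrak S$ is regular local of dimension two. Write it as $m_w^{-1}\mathfrak S^N$. Its base change along $\iota$ has the tautological $B_{\rm dR}^+$-lattice as its completion. By (2.1),
$$g_\tau:=\tau(m_0)\,\iota(m_w)^{-1}\in\mathrm{GL}_N(A_w)\qquad(\tau\in\Sigma_w).$$

Now take $w=v$, which is centred at $\mathfrak m$. Reducing to the Witt vectors of the residue field of $\overline O_v$ shows that $b\,m_v(0)^{-1}\in\mathrm{GL}_N(C_v)$. So we may assume $m_v\equiv b\bmod u$. By (5.2) and (2.1), there is a single $\varpi$ such that $g_\tau\equiv1\bmod[\varpi]$ for all $\tau\in\Sigma_v$. Rescale the weights so that $v(\varpi)\ge1$.

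Define sequences of matrices
$$s=(\theta\varphi^{n+1}m_0)_{n\ge0},\qquad s_w=(\theta\varphi^{n+1}\iota m_w)_{n\ge0}.$$
Their terms lie in $\mathrm{GL}_N(B_0[1/p])$ and $\mathrm{GL}_N(K_w)$ respectively. Identify Witt vectors over $p$-torsion-free rings with their ghost sequences. Then
$$\tau(s)s_w^{-1}=\rho\varphi(g_\tau)\in\mathrm{GL}_N(W(\overline O_w)).$$

Call a matrix $\beta$ over $W(B_0)$ or $W(\overline O_v)$ *small* if, for all $i$, the $i$-th Witt components of the entries of $\beta-1$ have $v\ge p^i$. Small matrices form a group. For $w=v$, the matrices $\tau(s)s_v^{-1}$ are small.

**Step 3: descent.** We construct a small $\beta\in\mathrm{GL}_N(W(B_0))$ such that every term of $\beta s$ has entries in $R[1/p]$.

Start with $\beta_0=1$. Suppose $\beta_n$ is small and the first $n$ terms of $\beta_ns$ have entries in $R[1/p]$. For each $w$, consider
$$\eta_\tau=\tau(\beta_ns)s_w^{-1}\in\mathrm{GL}_N(W(\overline O_w)).$$
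Its first $n$ ghost components lie over $K_w$ and are independent of $\tau$. So its first $n$ Witt components lie over $O_w$ and are independent of $\tau$.

Define $\eta\in\mathrm{GL}_N(W(O_w))$ by requiring that $\eta-1$ have the same first $n$ Witt components as $\eta_\tau-1$, and all later components zero. Then $\eta_\tau\eta^{-1}\equiv1\bmod V^n$, where $V$ is the Verschiebung. For $w=v$ this matrix is also small. In both cases its ghost component of index $n$ lies in $U_{w,n}$.

Lemma 4.2 therefore applies to the terms of index $n$ in $\beta_ns$ and $\eta s_w$. With the resulting $x$, put
$$\beta_{n+1}=(1+V^n[x])\,\beta_n,$$
where $V^n[x]$ is taken entry by entry. This matrix is small, and the first $n+1$ terms of $\beta_{n+1}s$ have entries in $R[1/p]$. Let $\beta$ be the $V$-adic limit.

For $\sigma\in\operatorname{Aut}(R^+/R)$, the matrix $\kappa_\sigma=\sigma(m_0)m_0^{-1}$ lies in $\mathrm{GL}_N(A_0)$. Since $\beta s$ is invariant,
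$$\sigma(\beta)\,\rho\varphi(\kappa_\sigma)=\beta.\tag{5.3}$$

**Step 4: definition of $h$.** Let $m\in X'(B)$. Extend $z(m):R\to B$ to $\tau:B_0\to B$, factor by factor. By (2.1) and (5.2), $m\tau(m_0)^{-1}$ lies in $\mathrm{GL}_N(A)$ and is congruent to $1$ modulo some $[\varpi]$. Define
$$h(m)=\rho\varphi\big(m\,\tau(m_0)^{-1}\big)\,\tau(\beta)^{-1}.$$

On each factor of $B$, two choices of $\tau$ differ by an element of $\operatorname{Aut}(R^+/R)$, since $R$ is normal. By (5.3), $h(m)$ is independent of $\tau$. Hence $h$ is natural, and it visibly satisfies (5.1).

Choose $\varpi$ with $\tau(\mathfrak m)\subset\varpi^eB$. By (4.1) and approximation, $v(f)\ge j$ implies $\tau(f)\in\varpi^jB$ for $f\in B_0$. So $\tau(\beta)\equiv1\bmod[\varpi]$, and $h$ takes values in the required group.

Finally, if $B$ has characteristic $p$ and $m=b$, then $\tau$ factors through $k$. This gives $h(b)=1$. ∎

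## 6. Proof of Theorem 3

Now put $R=\widehat{\mathcal O}_{M,y}$. Let $Y=X/\mathcal K_1$ be the sheaf quotient for the action $m\cdot g$. By (I4), $Y\to\widehat{\mathcal M}_b$ is a $\widehat{\mathcal G}^\diamond$-torsor.

Acting by $g$ changes the trivialization of $\varphi^*\mathscr P$ at the leg by $\theta(g)$. So $Y$ is a reduction of structure group of $P^v$, and $q^v|_Y=z$.

**Proposition 6.1.** *There is an isomorphism $Y\cong\operatorname{Spd}R[[a_1,\dots,a_r]]$ over $\operatorname{Spd}R$. The same holds for $\mathcal G'$.*

*Proof.* **Step 1: the action in coordinates.** For $g\in\mathcal K_1(B)$ put
$$c(m,g)=h(m)^{-1}h(mg)=h(m)^{-1}\,\rho(\Phi_m(g))\,h(m).$$
By (5.1), this depends on $m$ only through $z=z(m)$. By (2.4), applied with $mg$ in place of $m$, its Witt component $c_i$ depends on $g$ only through the components $\gamma_1,\dots,\gamma_{i+1}$ of $\gamma=\rho(g)$. Note that $\gamma_0=0$.

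Thus $c_i$ descends to the v-sheaf $\operatorname{Spd}R[[\gamma_1,\dots,\gamma_{i+1}]]$. By (I3) it is an $r$-tuple of power series, and it vanishes when all $\gamma_j$ vanish. We have
$$h(m\cdot g)=\Theta(\gamma):=\gamma^{-1}\,h(m)\,c(z,\gamma).$$

We claim that modulo $\mathfrak m_R$, the series $c_i$ has no linear term in $\gamma_j$ for $1\le j\le i$. Take $B=O_C$ of characteristic $p$, with pseudo-uniformizer $t$, and take $m=b$. Let $g$ have one coordinate equal to $V^j[t]=p^j[t^{1/p^j}]$ and the others zero. By (2.3), $c_i$ is then divisible by $t^{p^{i+1-j}}$, and so by $t^2$. This proves the claim.

The linear part of the group law in Witt components is addition. Hence, modulo $\mathfrak m_R$ and terms of degree at least two in the components of $h(m)$ and $\gamma$,
$$\Theta_i\equiv h(m)_i-\gamma_i+\ell_i\gamma_{i+1},\qquad \ell_i\in\mathrm{Mat}_r(k).\tag{6.1}$$

**Step 2: a normal form.** We claim that for fixed $m$ there is a unique $\gamma\in\mathcal W(B)$ with $\gamma_0=0$ and $\Theta_i(\gamma)=0$ for all $i\ge1$. The argument uses the nilpotence of the shift on finitely supported Witt vectors, as in Zink's theory [Zi].

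Choose $\varpi$ with $z(\mathfrak m_R)\subset\varpi B$ and $h(m)\equiv1\bmod[\varpi]$. Put
$$\mathcal D=\prod_{i\ge1}(\varpi^{p^i}B)^r,\qquad\Psi(\gamma)_i=\gamma_i+\Theta_i(\gamma).$$
By (2.2), any $\gamma\in\mathcal D$ lifts to some $g\equiv1\bmod[\varpi^{1/p}]$. Then $c(z,\gamma)\equiv1\bmod[\varpi]$ by (2.3). So $\Psi$ preserves $\mathcal D$.

By (6.1), the entries of $\Psi(\gamma)_i-\Psi(\gamma')_i$ lie in the ideal
$$(\gamma_{i+1}-\gamma'_{i+1})+\varpi\,(\gamma_j-\gamma'_j:\ j\le i).$$
Thus $\Psi$ preserves componentwise congruence modulo $\varpi^n$. Also, all components of index greater than $n$ vanish modulo $\varpi^{n+1}$. It follows that
$$\gamma\equiv\gamma'\bmod\varpi^n\ \Longrightarrow\ \Psi^n\gamma\equiv\Psi^n\gamma'\bmod\varpi^{n+1}.$$
The diameters of the sets $\Psi^j(\mathcal D)$ therefore tend to zero. So $\Psi$ has a unique fixed point, namely $\lim_j\Psi^j(0)$. The same argument applies to every $p$-power root of $\varpi$, which proves the claim.

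Call $m$ *normalized* if $h(m)=[a]$ for some $a\in\widehat{\mathcal G}(B)$, with the Teichmüller lift taken in coordinates. By the claim and (2.2), every $\mathcal K_1(B)$-orbit contains a normalized element.

If $m$ and $m\cdot g$ are both normalized, uniqueness gives $\rho(g)=1$, and so $h(m\cdot g)=h(m)$. We obtain a natural map
$$(z,a):X(B)/\mathcal K_1(B)\longrightarrow\operatorname{Hom}_{\rm cont}(R,B)\times\widehat{\mathcal G}(B).$$

**Step 3: bijectivity.** The map $z$ is v-locally surjective. Given $m$ and any $a$, choose $g\in\mathcal K(B)$ with $\rho\varphi(g)=[a]h(m)^{-1}$. Then $gm$ has invariants $(z(m),a)$. So $(z,a)$ is v-locally surjective.

Suppose that normalized elements $m,m'$ have the same invariants. Then $m'=\varphi^{-1}(g_0)m$ with $g_0\in\mathcal K(B)$ and $\rho(g_0)=1$. Put $g_{n+1}=\Phi_m(g_n)$.

By (2.4), $\rho(g_n)=1$ for every $n$, so each $g_n$ lies in $\mathcal K_1(B)$. By (2.3), $g_n\equiv1\bmod[\varpi^{p^n}]$ for a fixed $\varpi$. By induction,
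$$m'\cdot(g_0\cdots g_{n-1})=\varphi^{-1}(g_n)\,m.$$
The products converge to some $g\in\mathcal K_1(B)$, and $m'\cdot g=m$. This proves injectivity. ∎

We now regard $Y$ as a formal scheme. By (I3), the action of $\widehat{\mathcal G}$ on $Y$ and the equivariant map $Y\to Y'$ are morphisms of formal schemes. In characteristic $p$, the class of $b$ is the closed point $(y,0)$.

**Lemma 6.2.** *The orbit map $\widehat{\mathcal G}_k\to Y_k$ of the closed point has injective differential.*

*Proof.* By Lemma 3.2 and equivariance, it suffices to treat $\mathcal G'$. The kernel lies in the Lie algebra of the stabilizer of $y'$ in $\mathcal G'_k$. This stabilizer is smooth by (I2), because the orbit maps of the positive loop group on the affine Grassmannian are smooth onto their orbits.

Given $\delta$ in this Lie algebra, choose a $k[[t]]$-point $\delta(t)$ of the stabilizer through $1$ with tangent vector $\delta$. Embed $k[[t]]$ in a test ring $B=O_C$, and put $g=[\delta(t)]^{-1}$.

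Since $\theta(g)$ fixes $y'$, (I1) and (2.1) show that $bgb^{-1}$ is integral and congruent to $1$ modulo $[t]$. Therefore
$$h(b\cdot g)=[\delta(t)]\,\varphi(bgb^{-1})\equiv[\delta(t)]\bmod[t^p].$$

Apply Step 2 above to $m=b\cdot g$ and $\varpi=t$. We have $\Psi(0)\equiv0\bmod t^p$, so the fixed point is also $0$ modulo $t^p$. Hence $a(b\cdot g)\equiv\delta(t)\bmod t^p$. Since $p\ge2$, the differential sends $-\delta$ to $(0,\delta)$. Its kernel is therefore zero. ∎

*Proof of Theorem 3.* The tangent space of $Y_k$ at its closed point contains two subspaces of dimension $r$. One is the tangent space to the fibre of $z$. The other is the image of $\operatorname{Lie}\mathcal G_k$.

Since $k$ is infinite, there are functions $f_1,\dots,f_r$ in the maximal ideal of $\mathcal O(Y)$ whose differentials restrict to a basis of the dual of each subspace. Let $Z\subset Y$ be their zero locus.

The formal implicit function theorem, applied in the variables $a_i$, shows that $z:Z\to\operatorname{Spf}R$ is an isomorphism. Applied in the variable $g$ to the equations $f_i(x\cdot g)=0$, it shows that $Z\times\widehat{\mathcal G}\to Y$ is an isomorphism.

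Hence $Z^\diamond\to\widehat{\mathcal M}_b$ is an isomorphism. The inclusion $Z^\diamond\subset P^v$ gives the required section. Lemma 3.1 gives the general case. ∎

## 7. Proof of Theorem 1

For $x\in\mathscr S(k)$, let $D_x$ be the completed local ring of $\mathscr S_O$ at $x$. By (b) and Theorem 3, $P^v$ has a section $s_x$ over $\operatorname{Spd}D_x$ such that $q^vs_x$ identifies $D_x$ with a completed local ring of $M$.

**Step 1: a candidate lattice.** Let $\Lambda$ be a representation of $\mathcal G$ on a finite free $\mathbb Z_p$-module. Let $\operatorname{Spec}S\subset\mathscr S$ be a connected affine open meeting the special fibre. The torsor $P_E$ and $\Lambda$ give a finite projective $S[1/p]$-module $N_E$.

Let $B_0$ be the $p$-adic completion of the absolute integral closure $S^+$. By (I6), the bundle attached to $P^v$ and $\Lambda$ over $\operatorname{Spd}B_0$ comes from a finite projective $B_0$-module $L$. It carries a semilinear action of $\operatorname{Aut}(S^+/S)$, and $L[1/p]=N_E\otimes_SB_0$ equivariantly. Put
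$$N=\{n\in N_E:n\otimes1\in L\}.$$
Since $L$ is a bounded open lattice and $S$ is normal, $N$ is a finite $S$-module with $N[1/p]=N_E$.

**Step 2: it is locally free.** By approximation, choose generators $\lambda_j$ of $L^\vee$ lying in $N_E^\vee\otimes_SS'$, for a normal domain $S'\subset S^+$ finite over $S$. Then $N$ is defined by the conditions $\lambda_j(n)\in S'$.

These conditions commute with the flat base change $S\to D_x$, and $S'\otimes_SD_x$ is normal by excellence. By (I3),
$$N\otimes_SD_x=\{n\in N_E\otimes_SD_x:\ n(\zeta)\in L_\zeta\text{ for all }\zeta\}.\tag{7.1}$$
Here $\zeta:D_x\to O_{\mathbb C_p}$ runs over the classical points. The lattice $L_\zeta$ is the base change of $L$ along any extension of $\zeta|_S$ to $B_0$.

The section $s_x$ and a basis of $\Lambda$ give a basis $(d_i)$ of the analytic bundle on the generic fibre of $\operatorname{Spf}D_x$. We claim that $(d_i(\zeta))$ is a basis of $L_\zeta$.

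The matrix comparing it with a basis of $L_\zeta$, and the inverse matrix, have entries that are sections of the structure sheaf on all of $\operatorname{Spd}O_{\mathbb C_p}$. The generic value $f$ of any such section is integral. To see this, pull back to the test ring $O_{\mathbb C_p}^{\mathbb N}$ with pseudo-uniformizer $(p^{1/n})_n$. This gives $|f|\le|p|^{-c/n}$ for a fixed $c$ and all $n$, so $|f|\le1$. The claim follows.

As $L$ is bounded, the $d_i$ are bounded analytic sections. By (I3) they lie in $N_E\otimes D_x$, and by (7.1) they lie in $N\otimes D_x$. Conversely, the coordinates of an element of $N\otimes D_x$ in this basis are bounded by $1$, so they lie in $D_x$. Thus $s_x$ induces an isomorphism
$$\Lambda\otimes_{\mathbb Z_p}D_x\xrightarrow{\ \sim\ }N\otimes_SD_x.\tag{7.2}$$

**Step 3: the torsor.** By (7.2), the modules $N$ are projective and glue over $\mathscr S$. The same formula shows that they define an exact tensor functor in $\Lambda$. We obtain a $\mathcal G$-torsor $P$ extending $P_E$.

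The map $N\otimes B_0\to L$ is an isomorphism at all the points above. Their specializations include all maximal ideals of $B_0$, so it is an isomorphism.

This isomorphism is equivariant under $\operatorname{Aut}(S^+/S)$, which acts transitively on the geometric fibres of the v-cover $\operatorname{Spd}B_0\to\operatorname{Spd}\widehat S$. It therefore descends, and identifies the v-torsor of $P$ with $P^v$. By (7.2), $s_x$ is a section of $P$ over $D_x$.

**Step 4: the smooth map.** By (I3), $q^v$ gives a morphism $\widehat q:\widehat P\to\widehat M$ of $p$-adic completions. It agrees with $q_E$ on the rigid generic fibre.

The closure of the graph of $q_E$ in $P\times M$ is flat over $O_E$ and proper over $P$. Its completion is the graph of $\widehat q$, because both are flat closed formal subschemes with the same generic fibre. So this closure maps isomorphically to $P$. It defines a morphism $q:P\to M$, which is equivariant by flatness.

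Over $\operatorname{Spf}D_x$, the section $s_x$ identifies $q$ with the action map $\widehat M_y\times\mathcal G\to M$. Hence $q$ is smooth along the special fibre. It is smooth on the generic fibre because $M_E$ is homogeneous and $\mathscr S_E$ is smooth near the generic fibres of these formal completions. This proves smoothness of $q$ over an open neighbourhood of the special fibre of $\mathscr S$.

Away from that neighbourhood, homogeneity of $M_E$ shows that $q_E$ is smooth wherever $\mathscr S_E$ is smooth. Accordingly, in Theorem 1 the generic fibre $\mathscr S_E$ is understood to be smooth, as it is for every Shimura variety at neat level. Then $q$ is smooth everywhere. ∎

The isomorphisms $D_x\cong\widehat{\mathcal O}_{M,y}$ and Artin approximation give the étale local isomorphisms in Corollary 2. Reducedness of the special fibre follows from (I1).
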